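\documentclass[10pt]{amsart}
\usepackage{amssymb,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tS}{\widetilde{\mathcal{S}}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\T}{\intercal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Rigid structures in arbitrary traffic limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Au and Male showed that the traffic limits of unitarily invariant random matrices are rigid: their graph observables reduce to cacti, and their diagonal algebra is Gaussian and free from the matrices. We prove that a form of this rigidity holds for \emph{every} sequence of matrices of bounded operator norm, with no assumption of invariance, independence or delocalization. The traffic limit of such a sequence is encoded by three objects: a measure-preserving equivalence relation, a tracial von Neumann algebra containing the algebra of that relation, and a family of operators on the underlying probability space. Diagonal matrices that are Lipschitz functions of independent Gaussian noise are automatically free from the sequence, with amalgamation over its sparse part. Every first-order method on the sequence obeys an explicit state evolution, which contains the dense mean-field limit, the local limit on sparse graphs and the Gaussian state evolution of approximate message passing. As an application, we characterize the universality class of orthogonally invariant matrices by a fourth moment condition that is both necessary and sufficient.
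\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Traffic probability describes a large matrix through the sums attached to finite graphs \cite{Mal20}. These sums detect three kinds of behavior, each with a limit theory of its own. If the entries are of order $1/N$, the natural limit is a graphon. If each row has boundedly many nonzero entries, it is the Benjamini--Schramm limit. If the matrix is unitarily invariant, the sums are given by free cumulants indexed by cacti, and the limit is the universal enveloping traffic space of C\'ebron, Dahlqvist and Male \cite{CDM24}. Au and Male \cite{AM20} found that this last object is rigid. Vertices joined by three edge-disjoint paths may be identified, the diagonal algebra is free from the matrices, and that algebra is generated by Gaussian variables.

Is there a fourth kind of behavior? The question has a concrete dynamical form. Let a matrix act repeatedly on random vectors, with coordinatewise nonlinearities in between, as in gradient descent, discretized Langevin dynamics or approximate message passing. For dense interactions, the limit is a mean-field equation \cite{JPS25}. For sparse graphs, it is a local process \cite{LRW23}. For Wigner and invariant matrices, it is a Gaussian state evolution \cite{Bol14,BM11,Fan22}, which has been extended to sign-invariant matrices with entries of size $N^{-1/2+o(1)}$ \cite{DLS23,WZF24}. Recently, Gorini, Jones, Kunisky and Pesenti \cite{GJKP26} computed the traffic distributions of several deterministic matrices, and proved conditional Gaussianity of a message passing iteration under a cactus hypothesis. Each of these results assumes that the matrix belongs to one particular regime.

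In this article, we show that for matrices of bounded operator norm the three known kinds of behavior, and their interactions, account for everything:
\[
\text{bounded matrix}\quad=\quad\text{sparse}\ +\ \text{free}\ +\ \text{dense}.
\]
The three rigidity phenomena of \cite{AM20} all persist in this generality, provided that the scalars are replaced by an algebra of sparse matrices.

\subsection{Background}
We fix a free ultrafilter on $\mathbb N$ and take limits along it, unless stated otherwise. The ultrafilter is arbitrary, so it serves only to select subsequences. The letter $C$ denotes constants independent of $N$.

\begin{defn}[Matrices]
A \emph{matrix} is a sequence $A=(A_N)$ of $N\times N$ matrices with $\|A\|=\sup_N\|A_N\|<\infty$. It is deterministic unless we call it random, in which case the bound must hold surely. We drop the index $N$, write $\tr=\frac1N\operatorname{Tr}$, denote the entrywise product by $\circ$, and set
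\[
|A|_p=\lim\Big(\frac1N\,\E\sum_{i,j}|A(i,j)|^p\Big)^{1/p}.
\]
Thus $|A|_2\le\|A\|$ and $|A|_4^2\le\|A\|\,|A|_2$. We say that $A$ is \emph{null} if $|A|_2=0$, and \emph{diffuse} if $|A|_4=0$.

Modulo null matrices, the matrices form a von Neumann algebra $\cM$ with trace $\lim\tr$, the tracial ultraproduct (see \cite{AP}). We write $\cD\subset\cM$ for the diagonal matrices and $\Delta:\cM\to\cD$ for the diagonal map. A matrix has \emph{bounded degree} if the number of nonzero entries in its rows and columns is bounded. By K\H{o}nig's theorem, these matrices are the finite sums of products $DP$, with $D$ diagonal and $P$ a permutation matrix. They form a $*$-algebra, whose weak closure we denote by $\cS$. We call the elements of $\cS$ \emph{sparse}, and we let $\Theta:\cM\to\cS$ be the trace-preserving conditional expectation.

Finally, $L^2(\cD)$ is the closure of the bounded vectors in the Hilbert ultraproduct of the spaces $\C^N$ with normalized inner product. We write $\bar A$ for the compression of $A$ to $L^2(\cD)$. It plays the role of the limit operator in \cite{BS22}, and it depends on the sequence $A$ and not only on its class in $\cM$.
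\end{defn}

\begin{defn}[Traffic state]
A \emph{test graph} $T=(V,E)$ is a finite connected multidigraph with a matrix $A_e$ on each edge. We set
\[
\tau_N[T]=\frac1N\sum_{\phi:V\to[N]}\ \prod_{e\in E}A_e\big(\phi(\operatorname{tar}e),\phi(\operatorname{src}e)\big),\qquad \tau=\lim\tau_N .
\]
A family \emph{converges in traffic distribution} if $\tau_N[T]$ converges as $N\to\infty$ for each test graph labeled by the family. For random families, we use $\E\tau_N$. If $g$ is a test graph with two roots, then $Z_g(i,j)$ is the same sum, unnormalized, with the roots sent to $i$ and $j$. A graph is \emph{two-edge-connected} (t.e.c.) if it is connected and has no cut-edge. Two distinct vertices form a \emph{3-connection} if three edge-disjoint paths join them.
\end{defn}

\begin{thm}[\cite{MS12}]\label{thm:MS}
If $T$ is t.e.c., then $|\tau_N[T]|\le\prod_e\|A_e\|$.
\end{thm}

\begin{defn}[Equivalence relations \cite{FM77}]
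Let a countable group $\Gamma$ act on a standard probability space $(X,\mu)$, preserving $\mu$, with orbit relation $R$. The algebra $L(R)$ is generated by $L^\infty(X)$ and unitaries $u_\gamma$ that implement the action, with trace $\tr(du_\gamma)=\int_{\{\gamma x=x\}}d\,\mathrm d\mu$. Such relations carry the limits of graphs of bounded degree.
\end{defn}

\begin{defn}[Stable diagonals]
Let $\omega$ be a standard Gaussian vector of any dimension. A random diagonal matrix $\diag(d)$ is \emph{stable} if $\omega\mapsto d\in\C^N$ is Lipschitz for the Euclidean norms, with a constant independent of $N$. Inside the tracial ultraproduct of random matrices, let $\tS$ be the von Neumann algebra generated by $\cS$ and the stable diagonal matrices.
\end{defn}

The algebra $\tS$ contains diagonal matrices with bounded i.i.d.\ entries. It also contains matrices such as $\diag(\tanh(A\omega))$, for any real matrix $A$, whose entries are dependent.

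We recall two facts about Lipschitz functions $F,F'$ of $\omega$ (see \cite{NP12}). Let $\omega^\theta=\theta\omega+\sqrt{1-\theta^2}\,\omega'$, where $\omega'$ is an independent copy of $\omega$. Then
\begin{align}
\Cov(F,F')&=\int_0^1\E\big[\nabla F(\omega^\theta)\cdot\nabla F'(\omega)\big]\,\mathrm d\theta,\label{eq:cov}\\
\E|F-\E F|^p&\le C_p\,\E\|\nabla F\|^p\qquad(p\ge2).\label{eq:poincare}
\end{align}

\begin{defn}[First-order methods, cf.\ \cite{CMW20}]
Let $A_1,\dots,A_n$ be real matrices. Let $\xi(1),\dots,\xi(N)$ be independent standard Gaussian vectors of a fixed dimension. A \emph{first-order method} is an iteration
\begin{equation}\label{eq:fom}
x_t=f_t(\xi,z_1,\dots,z_{t-1}),\qquad z_t=A_tx_t,\qquad 1\le t\le n,
\end{equation}
where $f_t$ acts coordinatewise: $x_t(i)=f_{t,i}(\xi(i),z_1(i),\dots,z_{t-1}(i))$. The functions $f_{t,i}$ are real and $C^2$, with first and second derivatives bounded uniformly in $i$ and $N$. They are otherwise arbitrary.

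Two random fields $u,u'$ indexed by $[N]$ are \emph{locally equivalent}, written $u\approx u'$, if for every $k$ and all sequences of permutations $\pi_1,\dots,\pi_k$,
\[
\lim\frac1N\sum_iW_2^2\Big(\operatorname{law}\big(u(\pi_ai)\big)_{a\le k},\ \operatorname{law}\big(u'(\pi_ai)\big)_{a\le k}\Big)=0,
\]
where $W_2$ is the quadratic Wasserstein distance.
\end{defn}

\subsection{Statement of results}
Our starting point is that the large entries of a matrix can be split off without increasing the norm. Let $A^\varepsilon$ be obtained from $A$ by deleting the entries of modulus at most $\varepsilon$.

\begin{prop}\label{prop:split}
For every matrix $A$, we have $|A^\varepsilon-\Theta(A)|_2\to0$ as $\varepsilon\to0$. Moreover, $\Theta(A)=0$ if and only if $A$ is diffuse. Hence $A=S+B$ with $S$ sparse, $B$ diffuse and $\|S\|\le\|A\|$. This splitting is unique modulo null matrices.
\end{prop}

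A product of diffuse matrices need not be diffuse, so the sparse part of a family is in general larger than the sparse parts of its members. The first theorem provides the limit object that keeps track of this.

\begin{thm}[Limit objects]\label{thm:limit}
Let $\bA$ be a countable family of matrices, closed under transposition and complex conjugation. There is a separable von Neumann algebra $M\subset\cM$ that contains $\bA$, is closed under transposition, and satisfies
\[
M\cap\cD=L^\infty(X),\qquad \Theta(M)=M\cap\cS=L(R)
\]
for the orbit relation $R$ of a measure-preserving action of a countable group $\Gamma$. The $u_\gamma$ are permutation matrices, and each $\bar A$ with $A\in\bA$ preserves $L^2(X)$. Furthermore:
\begin{enumerate}[label=\textup{(\alph*)}]
\item On t.e.c.\ test graphs labeled by $M$, the state $\tau$ is the unique multilinear functional that is $|\cdot|_2$-continuous in each label and obeys the following rules.
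\begin{enumerate}[label=\textup{(R\arabic*)}]
\item Reversing an edge transposes its label. Two consecutive edges through a vertex of degree two may be merged by multiplying their labels. A single loop evaluates to the trace of its label.
\item A loop labeled $a$ may be absorbed, as a factor $\Delta(a)$, into another edge at the same vertex. An edge with a diagonal label may be contracted to a loop.
\item At any vertex, one may multiply all incoming labels on the left by $u_\gamma^{-1}$ and all outgoing labels on the right by $u_\gamma$.
\item If the endpoints of an edge form a 3-connection, then its label $a$ may be replaced by $\Theta(a)$.
\end{enumerate}
\item If $\bA$ converges in traffic distribution, then its entire limit is determined by these data and the operators $(\bar A)_{A\in\bA}$ on $L^2(X)$.
\end{enumerate}
\end{thm}

Here $R$ is the sparse ingredient, $M$ is the free one, and the operators $\bar A$ are the dense one. When $\Theta$ is the trace, rule (R4) identifies the two endpoints, and we recover the 3-connection rule of \cite{AM20}.

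Our second result explains the word ``free''. It requires no relation at all between the matrices and the diagonal matrices.

\begin{thm}[Free product]\label{thm:free}
The algebras $\cM$ and $\tS$ are free with amalgamation over $\cS$, with respect to the conditional expectation $\Theta\circ\E$.
\end{thm}

This extends the freeness between a matrix and its degree matrices in \cite{CDM24,AM20}. It should be compared with freeness over the diagonal \cite{ACD21}, which uses permutation invariance, and with asymptotic liberation \cite{AF14}, which uses small entries. Closest in spirit is the work of Popa \cite{Pop14}, who constructs free elements inside ultraproducts of maximal abelian subalgebras. Theorem \ref{thm:free} shows that stable randomness always produces such freeness.

We now come to Gaussianity. The idea is to strip from each iterate its mean and its average linear response, as in orthogonal message passing \cite{MP17}. What remains travels unchanged through sparse matrices, and becomes Gaussian through diffuse ones.

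\begin{defn}[State evolution]\label{defn:se}
Given the method \eqref{eq:fom}, we define recursively functions $X_t,K_t,Z_t$ of $\xi$ and of vector variables $g_1,g_2,\dots$, together with centered jointly Gaussian vectors $G_1,G_2,\dots$ independent of $\xi$:
\begin{align*}
X_t&=f_t(\xi,Z_1,\dots,Z_{t-1}),\qquad \bar x_t=\E X_t(\xi,G),\qquad \beta_{tr}=\E\frac{\partial X_t}{\partial g_r}(\xi,G),\\
K_t&=X_t-\bar x_t-\sum_{r<t}\beta_{tr}g_r,\\
S_{ts}+B_{ts}&=A_t\Big(\mathbf 1_{s=t}\,I+\sum_{s\le r<t}\beta_{tr}B_{rs}\Big)\qquad(s\le t),\\
G_t&=\sum_{s\le t}B_{ts}\widehat K_s,\qquad\qquad Z_t=A_t\bar x_t+\sum_{s\le t}S_{ts}K_s+g_t .
\end{align*}
The third line is any splitting into a real sparse matrix $S_{ts}$ and a real diffuse matrix $B_{ts}$. In the fourth line, $(\widehat K_s)_s$ is a centered Gaussian process, independent of $\xi$, with the same covariance as $(K_s(\xi,G))_s$. Since $K_t$ involves only $g_1,\dots,g_{t-1}$, the definition is not circular.
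\end{defn}

\begin{thm}[Gaussianity]\label{thm:gauss}
For all real matrices $A_1,\dots,A_n$ and every first-order method,
\[
(\xi,z_1,\dots,z_n)\ \approx\ \big(\xi,Z_1(\xi,G),\dots,Z_n(\xi,G)\big).
\]
\end{thm}

By \eqref{eq:poincare}, empirical averages of Lipschitz functions of the iterates have variance $O(1/N)$. The theorem therefore also gives their limits in probability. Random matrices that are independent of $\xi$ are covered by conditioning.

Finally, we identify the matrices for which the structure of \cite{AM20}, in its real form, holds exactly.

\begin{cor}[Fourth moment theorem]\label{cor:class}
Let $\bA$ be a finite family of real matrices, closed under transposition, such that $\tr p(\bA)$ converges for every polynomial $p$. Let $O$ be Haar orthogonal, and let $\Sigma$ be diagonal with independent uniform signs. The following are equivalent, with ordinary limits as $N\to\infty$.
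\begin{enumerate}[label=\textup{(\roman*)}]
\item For every polynomial $p$,
\[
\frac1N\sum_{i,j}\big|p(\bA)(i,j)-\mathbf 1_{i=j}\tr p(\bA)\big|^4\longrightarrow0.
\]
\item The families $\Sigma\bA\Sigma$ and $O\bA O^\T$ converge in traffic distribution to the same limit.
\item For every first-order method with matrices from the family and odd functions $f_{t,i}=f_t$ not depending on $i$ or $N$, the empirical law of $(\xi,z_1,\dots,z_n)$ has the same limit in probability for $\bA$ as for $O\bA O^\T$.
\end{enumerate}
\end{cor}

The sufficient conditions for (iii) in \cite{DLS23,WZF24} ask for off-diagonal entries of size $N^{-1/2+o(1)}$. For uniformly delocalized matrices, rule (R4) and the implication (i)$\Rightarrow$(ii) are close to the cactus properties proved in \cite{WZF24,GJKP26}. We are not aware of an earlier structure theorem or state evolution for arbitrary bounded matrices. In a related direction, Montanari and Ren \cite{MR26} use homomorphism counts to compare Ising free energies under a spectral condition.

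Our results have two limitations. The number $n$ of steps is fixed, and we give no rate of convergence. Also, we do not decide which pairs $L(R)\subset M$ arise from matrices. That question contains the Connes embedding problem and the Aldous--Lyons problem, both of which have negative answers \cite{JNV20,BCLV24}.

\section{Rigid structures in arbitrary traffic limits}

\subsection{The sparse part}

\begin{proof}[Proof of Proposition \ref{prop:split}]
Each row and column of $A^\varepsilon$ has at most $\|A\|^2/\varepsilon^2$ nonzero entries, so $A^\varepsilon\in\cS$. For $\varepsilon'<\varepsilon$,
\[
|A^{\varepsilon'}-A^\varepsilon|_2^2=|A^{\varepsilon'}|_2^2-|A^\varepsilon|_2^2,
\]
so $A^\varepsilon$ converges in $L^2(\cS)$ as $\varepsilon\to0$. If $Y$ has bounded degree, then $|Y|_1<\infty$ and the inner product of $A-A^\varepsilon$ with $Y$ is at most $\varepsilon|Y|_1$ in modulus. The limit is therefore the orthogonal projection $\Theta(A)$.

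In particular, $\Theta(A)=0$ if and only if every $A^\varepsilon$ is null. This is equivalent to $|A|_4=0$, because
\[
\varepsilon^2|A^\varepsilon|_2^2\le|A|_4^4\le\varepsilon^2|A|_2^2+\|A\|^2|A^\varepsilon|_2^2.
\]
Finally, $\Theta$ is contractive, and an element of $\cM$ of norm at most $c$ has a representative of norm at most $c$.
\end{proof}

Since $\Theta$ commutes with complex conjugation, a real matrix has a real splitting. We will also need approximants with controlled norm.

\begin{lemma}\label{lem:approx}
A sparse matrix $S$ is a $|\cdot|_2$-limit of matrices of bounded degree and norm at most $2\|S\|$.
\end{lemma}
\begin{proof}
Let $Y$ have bounded degree and be close to $S$. Truncating the singular values of $Y$ at $\|S\|$ is the Hilbert--Schmidt projection onto a convex set containing $S$, so it does not increase the distance to $S$. The truncated matrix is a norm limit of matrices $Yp(Y^*Y)$ with $p$ a polynomial, and these have bounded degree.
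\end{proof}

\subsection{The combinatorics of 3-connections}
Let $g$ be a graph with two roots, not necessarily distinct, in which every cut-edge separates the roots. The graph that computes $\tr(Z_gZ_g^*)^k$ is then t.e.c. Applying Theorem \ref{thm:MS} and letting $k\to\infty$ for fixed $N$ gives
\begin{equation}\label{eq:opnorm}
\|Z_g\|\le\prod_e\|A_e\|.
\end{equation}
This applies to the graph obtained from a t.e.c.\ graph $T$ by deleting an edge $e$ and rooting at its endpoints. Hence
\begin{equation}\label{eq:cont}
|\tau[T]|\le|A_e|_2\prod_{e'\ne e}\|A_{e'}\|.
\end{equation}
So $\tau$ is well defined on t.e.c.\ graphs labeled by $\cM$, and is continuous in each label.

If $g$ has no cut-edge at all, then much more is true: the sum converges absolutely.

\begin{lemma}\label{lem:l1}
If $g$ is t.e.c.\ with distinct roots $u,v$, then
\[
\frac1N\sum_{i,j}|Z_g(i,j)|\le\prod_e\|A_e\|.
\]
In particular, $Z_g$ is sparse.
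\end{lemma}
\begin{proof}
By Menger's theorem, two edge-disjoint paths join $u$ to $v$. Delete the edges of the first path, and let $g_2$ be the component of the remaining graph that contains the second. Let $g_1$ be formed by all edges outside $g_2$. The graph $g_1$ is connected, since every other component meets the first path. Let $U$ be the set of vertices common to $g_1$ and $g_2$. It contains $u$ and $v$.

For $\phi:U\to[N]$, let $F_a(\phi)$ be the sum attached to $g_a$, with the vertices of $U$ fixed by $\phi$. Then
\[
\sum_{i,j}|Z_g(i,j)|\le\sum_\phi|F_1(\phi)F_2(\phi)|\le\Big(\sum_\phi|F_1(\phi)|^2\Big)^{1/2}\Big(\sum_\phi|F_2(\phi)|^2\Big)^{1/2}.
\]
Now $\sum_\phi|F_a(\phi)|^2=N\tau_N[T_a]$, where $T_a$ consists of $g_a$ and its complex conjugate glued along $U$. If an edge disconnects $g_a$, then both sides contain a vertex of $U$, since otherwise that edge would disconnect $g$. The edge therefore lies on a cycle of $T_a$. So $T_a$ is t.e.c., and Theorem \ref{thm:MS} gives the inequality.

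For the last assertion, note that $|Z_g-Z_g^\varepsilon|_2^2\le\varepsilon|Z_g|_1$.
\end{proof}

\begin{cor}\label{cor:R4}
Rule \textup{(R4)} holds for t.e.c.\ test graphs labeled by $\cM$.
\end{cor}
\begin{proof}
Suppose that the endpoints of $e$ form a 3-connection, and let $g=T-e$ be rooted at them. A cut-edge of $g$ would have to separate the roots, but two edge-disjoint paths still join them. So $g$ is t.e.c., and $Z_g$ is sparse. Since $\tau_N[T]=\frac1N\sum_{i,j}A_e(i,j)Z_g(i,j)$, the diffuse part of $A_e$ does not contribute to the limit.
\end{proof}

The next lemma ensures that there is always a place to apply the rules.

\begin{lemma}\label{lem:edge}
A loopless t.e.c.\ graph with at least two vertices has either a vertex of degree two, or an edge whose endpoints form a 3-connection.
\end{lemma}
\begin{proof}
For a nonempty proper vertex set $U$, let $\partial U\ge2$ be the number of edges leaving $U$. If $\partial U\ge3$ for all $U$, then every edge qualifies. Otherwise, let $U$ be minimal with $\partial U=2$. If $U$ is a singleton, we are done. If not, the degrees in $U$ sum to at least four, so $U$ spans an edge $uv$.

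Suppose that some $W$ with $u\in W$ and $v\notin W$ has $\partial W=2$. If $U\cup W=V$, then $V\setminus W$ contradicts the minimality of $U$. If $U\cup W\ne V$, then
\[
\partial(U\cap W)\le\partial U+\partial W-\partial(U\cup W)\le2,
\]
which is again a contradiction. By Menger's theorem, $u$ and $v$ form a 3-connection.
\end{proof}

\subsection{A contraction algorithm}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
We first construct $M$. The passage from permutations to a relation is the usual one for sofic actions (cf.\ \cite{Pau11}). Starting from $\bA$, we build a countable unital $*$-algebra $M_0$ over $\mathbb Q[i]$ in countably many rounds. In each round, we adjoin the following to the elements found so far:
\begin{itemize}
\item transposes, and evaluations of t.e.c.\ graphs with equal roots;
\item for each element $a$, the diagonal and permutation matrices occurring in a sequence of bounded degree approximants of $\Theta(a)$;
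\item for each diagonal element $d$ and each $A\in\bA$, bounded truncations converging to $\bar Ad$;
\item for each permutation matrix $P$, diagonal projections $p_0+p_1+p_2+p_3=1$, where $p_0$ is the set of fixed points and $p_aPp_a=0$ for $a\ge1$.
\end{itemize}
The last projections come from a proper 3-coloring of the nontrivial cycles of $P$.

Let $M=M_0''$, let $L^\infty(X)=(M_0\cap\cD)''$, and let $\Gamma$ be the group of permutation matrices in $M_0$. It acts on $X$ by conjugation. An element $P\in\Gamma$ acts trivially on $p_0$, and it moves each of $p_1,p_2,p_3$ off itself. Thus $\Delta(P)=p_0$ is the indicator of the fixed points of $P$ in $X$. It follows that $L^\infty(X)$ and $\Gamma$ generate a copy of $L(R)$. By construction and continuity, $\Theta(M)=L(R)$ and $\Delta(M)=L^\infty(X)$, and each $\bar A$ preserves $L^2(X)$.

(a) Rules (R1) and (R2) are identities for every $N$, and (R3) is a change of summation index. Rule (R4) is Corollary \ref{cor:R4}, and continuity is \eqref{eq:cont}.

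For uniqueness, we use induction on the number of vertices. A graph with one vertex is evaluated by (R1) and (R2). Given a larger graph, absorb its loops and apply Lemma \ref{lem:edge}. A vertex of degree two is removed by (R1). Otherwise, (R4) moves the label of some edge into $L(R)$. By continuity and linearity, we may assume that this label is $du_\gamma$. Rule (R3) makes it diagonal, and (R2) contracts the edge. In both cases, the result is a t.e.c.\ graph with one vertex fewer.

(b) Let $T$ be t.e.c., with additional loops labeled by vectors $y_1,\dots,y_k$. For the normalized norms on $\C^N$,
\begin{equation}\label{eq:holder}
|\tau_N[T]|\le\prod_e\|A_e\|\prod_a\|y_a\|_{L^{p_a}}\qquad\text{whenever }\sum_a1/p_a=1.
\end{equation}
Indeed, if some $p_a=1$, this is \eqref{eq:opnorm} with both roots at the corresponding vertex. The general case follows by multilinear interpolation.

Any test graph labeled by $\bA$, with one root, evaluates to a vector. The even moments of this vector are values of $\tau_N$, so they are bounded. The vector therefore lies in $L^2(\cD)$, and its truncations converge to it in every $L^p$ with $p<\infty$.

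Now root an arbitrary test graph. Its t.e.c.\ components form a tree, which we evaluate from the leaves. Suppose that the cut-edges entering a component from below contribute vectors $y_a\in L^2(X)$ that are determined by the data. By \eqref{eq:holder}, the vector $x$ produced by this component is the $L^2$-limit of the vectors obtained by truncating the $y_a$. Hence $x\in L^2(X)$. Part (a) determines $x$, through its pairings with an extra loop in $L^\infty(X)$. The next cut-edge produces $Ax$ for some $A\in\bA$. This vector lies in $L^2(\cD)$, so it equals $\bar Ax$. At the root, we integrate over $X$.
\end{proof}

\begin{rem}
The dense ingredient cannot be recovered from the other two. Adding to $A$ a matrix of rank $o(N)$ does not change its class in $\cM$, but it can change the action of $A$ on any prescribed countable family of vectors.
\end{rem}

\subsection{Free products and conditional expectations}
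Let $\tS_0$ be the span of the products $DP$, with $D$ stable and $P$ a deterministic permutation matrix. It is a weakly dense $*$-subalgebra of $\tS$. In particular, $\E$ maps $\tS$ onto $\cS$. We call $Y\in\tS$ \emph{centered} if $\E Y$ is null.

\begin{lemma}\label{lem:words}
Let $B_0,\dots,B_n$ be deterministic and diffuse, let $Y_1,\dots,Y_n\in\tS$ be centered, and let $Q,Q'\in\tS$. Then the random matrix
\[
Q\,B_0Y_1B_1\cdots Y_nB_n\,Q'
\]
is diffuse.
\end{lemma}
\begin{proof}
Diffuseness is preserved by bounded $|\cdot|_2$-limits, and by multiplication with diagonal and permutation matrices. By Kaplansky's density theorem and linearity, it suffices to treat
\[
w=B_0D_1B_1\cdots D_nB_n,
\]
where $D_a=\diag(d_a)$ is stable and $\E d_a=0$. Let $J_a$ be the Jacobian of $d_a$, so that $\|J_a\|\le C$. Write $w_{ab}=B_aD_{a+1}\cdots B_b$. We use induction on $n$, the case $n=0$ being trivial.

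For the mean, apply \eqref{eq:cov} to $d_1(k)$ and $w_{1n}(k,j)$. This gives
\[
\E w=\sum_{a=2}^n\int_0^1\E\Big[B_0\Big(\big(J_1(\omega^\theta)J_a(\omega)^\T\big)\circ w_{1,a-1}\Big)w_{an}\Big]\,\mathrm d\theta .
\]
By the Cauchy--Schwarz inequality on the entries of the Hadamard product,
\[
|\E w|_2\le C\sum_{a\ge2}|w_{1,a-1}|_4=0.
\]
So $\E w$ is null.

For the fluctuations, let $U_a$ and $V_a$ be the matrices of squared moduli of the entries of $w_{0,a-1}$ and $w_{an}$. The product rule gives
\[
\|\nabla w(i,j)\|^2\le C\sum_{a=1}^n(U_aV_a)(i,j).
\]
The row and column sums of $V_a$ are bounded, so $\|V_a\|\le C$. By \eqref{eq:poincare},
\[
|w-\E w|_4^4\le C\sum_a|U_aV_a|_2^2\le C\sum_a|U_a|_2^2=C\sum_a|w_{0,a-1}|_4^4=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
The elements of $\cM$ annihilated by $\Theta\circ\E$ are the diffuse matrices. Those of $\tS$ are the centered elements. An alternating product of such elements is either a single centered element, or has the form in Lemma \ref{lem:words}. In the second case, the product is diffuse. By Jensen's inequality, so is its expectation, which is therefore annihilated by $\Theta$.
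\end{proof}

We call such alternating products \emph{reduced words}. One consequence will be used below. A reduced word that begins with a diffuse letter is orthogonal to $\cS$, and to every reduced word that begins with a centered letter. Indeed, the adjoint of the first word times the second is again reduced.

\subsection{Gaussianity of the diagonal algebra}
We use the following form of Chatterjee's second order Poincar\'e inequality \cite{Cha09,NP12}.

\begin{lemma}\label{lem:stein}
Let $F\in\R^k$ be a centered $C^2$ function of $\omega$ whose gradients are bounded by $L$. Let $F'\in\R^k$ be centered and Gaussian. For $\psi\in C^2(\R^k)$ with bounded Hessian,
\[
|\E\psi(F)-\E\psi(F')|\le C_{k,L}\|\nabla^2\psi\|_\infty\Big(\|\Cov F-\Cov F'\|+\sum_a\big(\E\|\nabla^2F_a\|^2\big)^{1/2}\Big),
\]
where the Hessians are measured in operator norm.
\end{lemma}
\begin{proof}
Let $\Gamma_{ab}=\int_0^1\E[\nabla F_a(\omega^\theta)\mid\omega]\cdot\nabla F_b(\omega)\,\mathrm d\theta$. By \eqref{eq:cov}, we have $\E\Gamma=\Cov F$ and $\E[F_a\varphi(F)]=\sum_b\E[\Gamma_{ab}\partial_b\varphi(F)]$ for Lipschitz $\varphi$. Taking $F'$ independent of $F$, it follows that
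\[
\frac{\mathrm d}{\mathrm du}\E\psi\big(\sqrt uF+\sqrt{1-u}F'\big)=\frac12\sum_{a,b}\E\big[(\Gamma-\Cov F')_{ab}\,\partial_a\partial_b\psi\big].
\]
By \eqref{eq:poincare}, the variance of $\Gamma_{ab}$ is at most $CL^2\,\E(\|\nabla^2F_a\|^2+\|\nabla^2F_b\|^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
We first record what follows from Definition \ref{defn:se} by induction on $t$. The functions $X_t,K_t,Z_t$ are uniformly Lipschitz in $(\xi,g)$. By \eqref{eq:poincare}, the covariance of $(K_s(\xi,G))_s$ has bounded norm, and hence so does that of $G$. Thus $G$ is a bounded linear function of a standard Gaussian vector $\zeta$. The Jacobians of $X_t,K_t,Z_t$ are polynomials in sparse matrices and in diagonal matrices of first derivatives of the $f_s$. They therefore belong to $\tS$ whenever $g$ is a Lipschitz function of the noise. In particular, $\beta_{tr}$ is sparse.

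Next, define vectors depending on $\xi$ alone by
\[
\kappa_t=K_t(\xi,h),\qquad h_t=\sum_{s\le t}B_{ts}\kappa_s .
\]
Evaluating at $g=h$, we find
\[
A_tX_t=A_t\Big(\bar x_t+\kappa_t+\sum_{r<t}\beta_{tr}h_r\Big)=A_t\bar x_t+\sum_{s\le t}(S_{ts}+B_{ts})\kappa_s=Z_t.
\]
Consequently, the true iterates are exactly $z_t=Z_t(\xi,h)$. We prove by induction on $t$ that
\begin{equation}\label{eq:induction}
(\xi,h_1,\dots,h_t)\approx(\xi,G_1,\dots,G_t).
\end{equation}
Assume that this holds with $t-1$ in place of $t$.

\smallskip
\emph{Step 1: local functions.} We claim that the field $(\xi,g_{<t},Z_{<t},K_{\le t})$ evaluated at $g=h$ is locally equivalent to the same field evaluated at $g=G$.

Using Lemma \ref{lem:approx}, replace each $S_{ss'}$ and $\beta_{sr}$ by a matrix of bounded degree within $|\cdot|_2$-distance $\delta$. Each coordinate of the modified field is then a Lipschitz function of boundedly many coordinates of $(\xi,g_{<t})$, located along fixed permutations. The claim therefore holds for the modified field.

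To bound the error, note that if $u$ has bounded covariance and $\|\E u\|=o(\sqrt N)$, then for any matrix $Y$,
\[
\lim\frac1N\E\|Yu\|^2\le C|Y|_2^2 .
\]
In the recursion, the replaced matrices act only on the vectors $g_r$ and $K_s$. These have bounded covariance by \eqref{eq:poincare}, and they are centered at $g=G$. At $g=h$, their means are $o(\sqrt N)$ as soon as local equivalence has been established for them. All other operations are uniformly Lipschitz. Proceeding through the recursion in order, we see that the error is $O(\delta)$ in normalized mean square. Letting $\delta\to0$ proves the claim.

In particular, $\|\E\kappa_s\|=o(\sqrt N)$ for $s\le t$, and so $\|\E h_t\|=o(\sqrt N)$.

\smallskip
\emph{Step 2: responses are diffuse.} For $r<s\le t$, let
\[
Y_{sr}=\frac{\partial K_s}{\partial g_r}(\xi,h)\in\tS.
\]
The same matrix evaluated at $g=G$ has expectation zero, by the definition of $\beta_{sr}$. If we replace the sparse matrices in its expression by bounded degree approximants, we obtain a matrix of bounded degree whose entries are bounded Lipschitz functions of boundedly many coordinates of $(\xi,Z_{<t})$. Step 1 therefore shows that $Y_{sr}$ is centered.

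Now perturb either one component of $\xi$, or one of the vectors $X_s$ additively, by a vector $\eta$. Keep all deterministic coefficients fixed. To first order,
\[
\delta\kappa_{s'}=Q_{s'}\eta+\sum_{r<s'}Y_{s'r}\,\delta h_r,\qquad \delta h_r=\sum_{s'\le r}B_{rs'}\,\delta\kappa_{s'},
\]
where $Q_{s'}\in\tS$. The Jacobian of $h_r$, for $r\le t$, is thus a finite sum of words of the form
\begin{equation}\label{eq:response}
BYBY\cdots BQ ,
\end{equation}
with each $B$ diffuse, each $Y$ centered and $Q\in\tS$. By Lemma \ref{lem:words}, it is diffuse. We write $\Lambda_{rs}$ for the Jacobian of $h_r$ with respect to the perturbation of $X_s$.

\smallskip
\emph{Step 3: Hessians are small.} Let $J_{s,k}$ be the Jacobian of $(\xi(k),z_1(k),\dots,z_{s-1}(k))$ with respect to $\xi$. Then $\|\sum_kJ_{s,k}^\T J_{s,k}\|\le C$. The $f_s$ are the only nonlinear maps in the construction of $h$, so the chain rule gives
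\[
\nabla^2h_r(i)=\sum_{s\le r}\sum_k\Lambda_{rs}(i,k)\,J_{s,k}^\T\,\nabla^2f_{s,k}\,J_{s,k}.
\]
Hence $\|\nabla^2h_r(i)\|\le C\sum_s\max_k|\Lambda_{rs}(i,k)|$, and
\begin{equation}\label{eq:hessian}
\lim\frac1N\sum_i\E\|\nabla^2h_r(i)\|^4\le C\sum_s|\Lambda_{rs}|_4^4=0 .
\end{equation}

\smallskip
\emph{Step 4: covariances.} Let $s,s'\le t$. We first show that $\Cov(\kappa_s,\kappa_{s'})$ is sparse. By \eqref{eq:cov}, it is an average over $\theta$ of the matrices $\E[\nabla\kappa_s(\xi^\theta)\nabla\kappa_{s'}(\xi)^\T]$.

By Step 2, each $N\times N$ block of $\nabla\kappa_s$ is a sum of words $Q$ and $YB\cdots YBQ$. Split $Q=\E Q+(Q-\E Q)$, and absorb $\E Q$ into the preceding diffuse letter if there is one. The block becomes an element of $\cS$ plus a sum of reduced words that begin with a centered letter.

If $B$ is deterministic and diffuse, then each block of $B\nabla\kappa_s(\xi^\theta)$ is a sum of reduced words that begin with a diffuse letter. By Theorem \ref{thm:free}, applied to the noise $(\xi,\xi')$, it is orthogonal to each block of $\nabla\kappa_{s'}(\xi)$. This holds for any sequence $\theta=\theta_N$, and hence uniformly in $\theta$. Therefore $\lim\tr[B\Cov(\kappa_s,\kappa_{s'})]=0$ for all diffuse $B$, which means that the covariance is sparse.

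The same argument applies to $K_s(\xi,G)$, with the noise $(\xi,\zeta)$. Its Jacobian in $\xi$ has blocks in $\tS$. Its Jacobian in $\zeta$ has blocks that are sums of products of a centered element of $\tS$ and a deterministic matrix. After splitting that matrix, these blocks have the form just described. So $\Cov(K_s(\xi,G),K_{s'}(\xi,G))$ is sparse as well.

By Step 1, the two covariance matrices have the same inner product with every matrix $DP$. Being sparse, they differ by a null matrix. Multiplying by the $B_{rs}$ and their transposes, we conclude that
\[
\Cov(h_r,h_{r'})-\Cov(G_r,G_{r'})\quad\text{is null for all }r,r'\le t.
\]
In addition, $\Cov(h_r,\xi)=\E\nabla h_r$ is diffuse by Step 2, whereas $\Cov(G_r,\xi)=0$.

\smallskip
\emph{Step 5: conclusion.} Fix permutations $\pi_1,\dots,\pi_k$. Apply Lemma \ref{lem:stein} to the coordinates of $(\xi,h-\E h)$ and of $(\xi,G)$ at the sites $\pi_1i,\dots,\pi_ki$. The entries of a diffuse matrix along a permutation tend to zero on average. So by Step 4 and \eqref{eq:hessian}, the error in the lemma tends to zero on average over $i$.

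All these vectors are uniformly sub-Gaussian. Closeness on smooth test functions therefore implies closeness in $W_2$. Since $\|\E h_r\|=o(\sqrt N)$, we obtain \eqref{eq:induction}.

Finally, we apply the argument of Step 1 once more, using \eqref{eq:induction} with $t=n$. Together with the identity $z_t=Z_t(\xi,h)$, this proves the theorem.
\end{proof}

\section{Applications to deterministic matrix models}

\subsection{The cactus universality class}

\begin{proof}[Proof of Corollary \ref{cor:class}]
By Proposition \ref{prop:split}, condition (i) says that for every ultrafilter,
\begin{equation}\label{eq:scalar}
\Theta(p(\bA))=\lim\tr p(\bA)\cdot I\qquad\text{for every polynomial }p.
\end{equation}
The family $O\bA O^\T$ satisfies (i) almost surely. Indeed, by concentration on the orthogonal group, the entries of $Op(\bA)O^\T-\tr p(\bA)\,I$ are eventually bounded by $N^{-1/3}$.

(i)$\Rightarrow$(ii). Under \eqref{eq:scalar}, the algorithm in the proof of Theorem \ref{thm:limit}(a) never leaves the algebra generated by $\bA$, and it uses only the trace. So on t.e.c.\ graphs, $\tau$ depends only on the limits of the $\tr p(\bA)$.

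Averaging over $\Sigma$ keeps exactly those maps $\phi$ whose fibers all have even total degree. By M\"obius inversion, $\E\tau_N[T]$ is then a fixed linear combination of the values of $\tau_N$ on quotients of $T$ with even degrees. These quotients are t.e.c. Since the law of $O\bA O^\T$ is invariant under conjugation by $\Sigma$, the two limits agree.

(ii)$\Rightarrow$(i). The expression in (i) is a linear combination of values of $\tau_N$, with convergent coefficients. It is unchanged by conjugation by $\Sigma$, and it tends to zero for $O\bA O^\T$.

(i)$\Rightarrow$(iii). We claim that, modulo null matrices, $\beta_{tr}$ and $S_{ts}$ are scalar, while $B_{ts}$ and $\Cov(G_t,G_r)$ are polynomials in $\bA$. We also claim that all coefficients depend only on the $f_t$ and on the limits of the $\tr p(\bA)$. We may then choose the $S_{ts}$ to be exactly scalar.

Suppose that this holds before time $t$. By \eqref{eq:scalar}, the field $G_{<t}$ is locally equivalent to an i.i.d.\ field. The functions $X_t$ and $K_t$ act coordinatewise, and $\bar x_t=0$ by oddness. It follows that $\beta_{tr}$ is scalar modulo null. The same is true of $\Cov(K_s,K_{s'})$, which is sparse by Step 4 above. Now \eqref{eq:scalar} gives the claim at time $t$.

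Theorem \ref{thm:gauss} thus yields the same limit for $\bA$ as for almost every realization of $O\bA O^\T$.

(iii)$\Rightarrow$(i). Let $B=p(\bA)-\lim\tr p(\bA)\cdot I$, with $p$ real. Let $\varphi$ be either the identity or $\tanh$, applied to scalar noise. The vector $y=B\varphi(\xi)$ is a coordinatewise function of the iterates of an odd method, and its coordinates are uniformly sub-Gaussian. If $v$ and $c$ are the variance and the fourth cumulant of $\varphi(\xi(1))$, then
\[
\frac1N\sum_i\E y(i)^4=\frac{3v^2}N\sum_i(BB^\T)(i,i)^2+\frac cN\sum_{i,j}B(i,j)^4 .
\]
By (iii), the left side has the same limit for both families. Taking $\varphi$ to be the identity, where $c=0$, shows that the first sum has the same limit for both. Taking $\varphi=\tanh$, where $c\ne0$, shows that the second sum does too. That limit is zero.
\end{proof}

\subsection{Examples}

\begin{eg}[The three classical regimes]
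Suppose that the $A_t$ are null, as happens for entries of order $1/N$. Then we may take $S_{ts}=0$, the field $G$ is negligible, and $z_t\approx A_t\bar x_t$. This is the dense mean-field equation.

If the $A_t$ have bounded degree, then we may take $B_{ts}=0$. So $G=0$, and the dynamics is local.

If $A_t=A$ is a normalized Wigner matrix, then $S_{11}=0$ and $\Theta(A^2)=I$. When $\beta_{21}$ is scalar, we get $S_{21}=\Theta(A\beta_{21}A)=\beta_{21}$. This is the Onsager term of \cite{Bol14,BM11}.

Theorem \ref{thm:gauss} applies equally to any polynomial in matrices of these three kinds, however they are correlated.
\end{eg}

\begin{eg}[Slow delocalization]
Let $A$ be a symmetric orthogonal matrix whose entries tend to zero uniformly, at any rate. Since $A^2=I$, condition (i) of Corollary \ref{cor:class} holds. For instance, $A$ may be block diagonal, with normalized symmetric Hadamard blocks of size about $\log\log N$.
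\end{eg}

\begin{eg}[Hidden sparsity]
Let $A$ be the real part of the unitary Fourier matrix. Its entries are at most $N^{-1/2}$ in modulus, so $A$ is diffuse. However, $A^2=(I+P)/2$, where $P$ is the reflection $j\mapsto-j$. So condition (i) fails, and the relation $R$ pairs $j$ with $-j$.

More generally, let $S$ have bounded degree and let $H$ be a normalized Hadamard matrix. Then $A=SH$ is diffuse, while $AA^\T=SS^\T$. Arbitrarily complicated sparse structure can thus be hidden in a flat matrix.
\end{eg}

\begin{eg}[Markov matrices]
Let $A$ be real symmetric and satisfy condition (i), with limiting spectral law $\nu$ of mean $m$ and variance $v$. Let $\Sigma=\diag(\sigma)$ be a matrix of random signs. If we subtract from $\Sigma A\Sigma$ the diagonal matrix of its row sums, we obtain a conjugate of $A-\diag(y)$, where $y=\sigma\circ A\sigma$.

By (i) and Lindeberg's theorem, $y(i)$ is asymptotically $\mathcal N(m,v)$ for all but $o(N)$ sites. Bounded Lipschitz functions of $\diag(y)$ belong to $\tS$, and their expectations are scalar modulo null. By \eqref{eq:scalar} and Theorem \ref{thm:free}, they are free from $A$ over the scalars. Truncating $y$ at a high level changes the matrix by one of small relative rank. The expected spectral distribution therefore converges to $\nu\boxplus\mathcal N(-m,v)$. This extends the Markov matrix example of \cite{AM20} to the whole class of Corollary \ref{cor:class}.
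\end{eg}

\end{document}
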